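\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Out}{Out}

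\title{Distinguishing random groups using finite quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a random group with $d$ generators and $k$ relators, where $1\leq k\leq d-2$, is determined by its finite quotients among all finitely generated, residually finite groups. In particular, almost every one-relator group on at least three generators is profinitely rigid in the absolute sense. Furthermore, the group is determined up to conjugacy as a subgroup of its profinite completion, so in the one-relator case every automorphism of the completion is inner. Finally, we prove that a virtually special group is never the smaller member of a non-trivial Grothendieck pair.
\end{abstract}

Two finitely generated groups have the same finite quotients exactly when their profinite completions are isomorphic. For 3-manifold groups, a great deal is now known about what the completion remembers. Wilton and Zalesskii showed that it detects the geometry \cite{WZ}, and Liu that it determines a finite-volume hyperbolic manifold up to finite ambiguity \cite{Liu}. Recently, Xu proved that it distinguishes the lattices in $\mathrm{PSL}_2(\C)$ from one another \cite{Xu} (see also \cite{Hou}).

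These theorems compare a group with others of the same kind. A finitely generated, residually finite group $G$ is \emph{profinitely rigid}, in the absolute sense, if \emph{every} finitely generated, residually finite group $\Lambda$ with $\wh\Lambda\cong\wh G$ is isomorphic to $G$. This is much harder to establish, since nothing is assumed about $\Lambda$. The first examples containing a non-abelian free group were found by Bridson, McReynolds, Reid and Spitler \cite{BMRS1,BMRS2}. As far as we know, the only non-elementary hyperbolic groups for which a proof has appeared are particular arithmetic Fuchsian and Kleinian groups, chosen because they have very few representations.

Our main theorem shows that profinite rigidity is in fact typical. Fix $d$ and $k$, and let
\[
G=\langle x_1,\ldots,x_d\mid w_1,\ldots,w_k\rangle~,
\]
where the $w_r$ are chosen independently and uniformly among the cyclically reduced words of length $n$. A property holds \emph{generically} if its probability tends to $1$ as $n\to\infty$.

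\begin{letterthm}\label{thm: A}
If $1\leq k\leq d-2$ then, generically, $G$ is profinitely rigid.
\end{letterthm}

These groups are torsion-free, hyperbolic and virtually special, and they have large representation varieties. We are not aware of an earlier result that distinguishes them even from each other by their finite quotients. The closest is the theorem of Hughes and Kudlinska that generic free-by-cyclic groups are determined up to finite ambiguity within a class of free-by-cyclic groups \cite{HK}.

Theorem \ref{thm: A} follows from a stronger statement, which can be thought of as a profinite form of Mostow rigidity.

\begin{letterthm}\label{thm: B}
If $1\leq k\leq d-2$ then the following holds generically. For every finitely generated, residually finite group $\Lambda$ and every isomorphism $\Phi:\wh\Lambda\to\wh G$, the subgroup $\Phi(\Lambda)$ is conjugate to $G$ in $\wh G$.
\end{letterthm}

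In particular, $\Out(G)\to\Out(\wh G)$ is surjective. Kapovich, Schupp and Shpilrain proved that $\Out(G)$ is generically trivial when $k=1$ \cite{KSS}, so in that case every automorphism of $\wh G$ is inner. Our methods do not apply to free groups, or to presentations of deficiency less than two.

The last step of the proof works in much greater generality. We call a group \emph{virtually special} if a subgroup of finite index is the fundamental group of a compact special cube complex \cite{HW}.

\begin{letterthm}\label{thm: C}
Let $G$ be a virtually special subgroup of a finitely generated, residually finite group $\Lambda$. If the inclusion induces an isomorphism $\wh G\to\wh\Lambda$ then $G=\Lambda$.
\end{letterthm}

Jaikin-Zapirain and Lubotzky call this property \emph{left Grothendieck rigidity}, and established it for free groups and surface groups, among others \cite{JL}. Theorem \ref{thm: C} applies to all right-angled Artin groups and all finite-volume hyperbolic 3-manifold groups. The roles of $G$ and $\Lambda$ cannot be exchanged, by the examples of Platonov and Tavgen' \cite{PT}.

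\medskip

We finish the introduction with a sketch of the proof of Theorem \ref{thm: B}. Regard $G$ and $\Lambda$ as dense subgroups of one profinite group $\Pi$. By Theorem \ref{thm: C}, it is enough to conjugate $G$ into $\Lambda$.

For fibred 3-manifolds, Liu matched conjugacy classes on the two sides by reading periodic orbits from twisted Alexander polynomials \cite{Liu}. That idea is our starting point. Our groups have negative Euler characteristic, so their Alexander polynomials vanish and a substitute is needed. We show that, generically, $G$ carries a 2-cycle with coefficients in a character. The cycle defines a pairing on twisted first cohomology, and the substitute is the discriminant of this pairing (Section \ref{sec: disc}). Its leading terms are governed by the shape of the relators near a few peaks and troughs of a height function. Generically, some height function exhibits any shape that we care to prescribe (Section \ref{sec: generic}).

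To use the discriminant on the other side, we first show that $\Lambda$ embeds in a free pro-$\ell$ group (Section \ref{sec: rep}) and has the same image as $G$ in the abelianization of $\Pi$ (Section \ref{sec: ab}). A theorem of Kielak then expands the discriminant as a series of elements of $\Lambda$. Comparing the two expansions, we find that certain short words in $G$ have powers conjugate into $\Lambda$ (Section \ref{sec: conj}). It remains to choose the conjugators consistently. Three elements $a,b,ab$ bound a pair of pants, and the intersection forms of a few such pairs of pants recover $a$ and $b$ simultaneously inside a skew field that contains $\Lambda$. Taking leading terms gives the conjugation (Section \ref{sec: pants}). Theorem \ref{thm: C} is proved in Section \ref{sec: special}, which can be read independently.

\section{Generic presentations}\label{sec: generic}

Let $F$ be the free group on $x_1,\ldots,x_d$, and let $\ee$ be the $k\times d$ matrix of exponent sums of the relators. A random reduced word is a finite-state Markov chain. Its path in $\Z^d$ converges after rescaling to a Brownian motion. Its image in a finite quotient of $F$ equidistributes, either in the whole group or in a coset of a subgroup of index two. A definite proportion of reduced words are cyclically reduced, so these facts may be used to prove that a property is generic.

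\begin{lemma}\label{lem: standard}
Fix finitely many pairs of elements of $F$, each with linearly independent images in $\Z^d$. Generically:
\begin{enumerate}
\item the presentation is aspherical, and $G$ is torsion-free, hyperbolic and virtually special;
\item $\ee$ has rank $k$, and each pair is linearly independent in $H_1(G;\Q)$;
\item each pair is a basis of a free profinite subgroup of $\wh G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Generically the presentation is $C'(1/6)$ and no relator is a proper power, so item 1 follows from \cite{Wise,Agol}. Item 2 follows from the central limit theorem, since $d\geq k+2$. Each pair generates a subgroup of infinite index in $F$, so generically no subword of length $n/10$ of a relator can be read in its Stallings graph \cite{AO}. The reduced words in this subgroup are then geodesic in $G$. It therefore embeds as a quasiconvex subgroup, and so is a virtual retract \cite{HW}. This gives item 3.
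\end{proof}

\subsection{Slopes}

A \emph{slope} is a homomorphism $\phi:G\to\Q$ such that, after permuting and inverting the generators, $t=x_d$ satisfies $\phi(t)=1>|\phi(x_i)|$ for all $i<d$. The \emph{height} $h_i$ of a letter $i$ of a relator is the average of the values of $\phi$ on the prefixes that end just before and just after it.

A \emph{zigzag} consists, for each $r$, of a non-empty, cyclically ordered sequence of letters of $w_r$ other than $t^{\pm1}$, designated alternately as \emph{peaks} and \emph{troughs}. Repetitions are allowed. Its \emph{weight} is the sum of the heights of the peaks minus the sum of the heights of the troughs.

Zigzags control cup products. Let $\alpha,\beta$ be 1-cocycles that vanish on $t$. If the letter $i$ of $w_r$ is $x^{\pm1}$, write $\pm g_i$ for its contribution to the Fox derivative $\partial w_r/\partial x$, and put $\alpha_i=\pm g_i\alpha(x)$. Then $\sum_{i\in w_r}\alpha_i=0$, and the value of $\alpha\cup\beta$ on the $r$th cell is
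\begin{equation}\label{eqn: cup}
\sum_{i,j\in w_r}\Omega_{ij}\,\alpha_i\otimes\beta_j~.
\end{equation}
Here $\Omega_{ij}=1$ if $i$ precedes $j$, or if $i=j$ is an inverse letter, and $\Omega_{ij}=0$ otherwise. On vectors with zero sum, $\Omega$ is the linking form of $0$-cycles on a circle.

We now fix some words. Put
\[
u_1=x_1t^{-1}x_1^{-1},\qquad u_2=u_1t^{-3}x_1^{-1},\qquad u_{i+1}=u_it^{-3}x_ix_1^{-1}\quad(2\leq i<d),
\]
and $y=u_d$. The $u_i$ form a basis of $F$, and
\[
\partial y/\partial x_1=1-u_1-\cdots-u_d~.
\]
Every slope is negative on the $u_i$ and on the terms of $\partial y/\partial x_i$ for $1<i<d$. Let $a_1=u_1u_2$ and $a_i=u_i$ for $i\geq2$; this is another basis of $F$. Let $\cS$ be the set of non-trivial words $a_i^ma_j^{m'}$ with $i\neq j$ and $0\leq m,m'\leq4$, and let $D$ be an integer greater than their lengths. Every element of $\cS$ is a positive word in the $u_i$, with non-zero exponent sum in $x_1$.

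\begin{definition}
A slope is \emph{sharp} if there is a zigzag $\mathcal Z$ of distinct letters with the following properties.
\begin{enumerate}
\item Its peaks are $x_1,\ldots,x_{d-1}$ in some order, and so are its troughs.
\item The peak $x_1$ begins a subword $y$ that contains no other letter of $\mathcal Z$.
\item It has maximal weight among zigzags with $d-1$ peaks. Any such zigzag with weight within $D+2$ of the maximum is obtained from $\mathcal Z$ by moving the peak $x_1$ inside $y$.
\end{enumerate}
\end{definition}

\begin{definition}
A slope is \emph{simple} if the following hold.
\begin{enumerate}
\item Each $w_r$ has a unique highest letter and a unique lowest letter, and both are $x_r$.
\item Among zigzags with two peaks in each relator, exactly one has maximal weight. In $w_r$, its peaks are the highest letter and a letter $x_{k+1}$, and its troughs are the lowest letter and a letter $x_{k+1}$.
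\item The height $b_r$ of this second peak above this second trough is different for different $r$.
\end{enumerate}
\end{definition}

The first condition on a simple slope is a form of Brown's criterion \cite{Brown}. The next proof adapts the insertion argument of Sapir and \v Spakulov\'a \cite{SS}; see also \cite{KKW}.

\begin{proposition}\label{prop: slopes}
Generically, $G$ has a sharp slope and a simple slope.
\end{proposition}
\begin{proof}
We first show that any slope can be made sharp by a bounded modification of the relators. Take a zigzag of maximal weight with $d-1$ peaks. Next to each of its letters insert a word $pt^Lvt^{-L}p'$, where $v$ is the required letter or the word $y$, and $L$ is positive at peaks and negative at troughs. The words $p,p'$ have length bounded independently of $L$, and are chosen to prevent cancellation and to make all exponent sums zero. The heights of the old letters do not change.

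Each inserted word raises the weight of a zigzag by at most $|L|+O(1)$. It raises it by more than $O(1)$ only if the zigzag uses a letter of $v$ in the intended role. So the slope becomes sharp if $|L|$ is a large enough constant.

A slope can be made simple in the same way. A maximal zigzag contains, in each relator, a highest and a lowest letter other than $t^{\pm1}$, since these can be exchanged for the peak or trough in the same arc. We use larger values of $|L|$ at those letters, and choose the remaining values from a fixed finite set so that the $b_r$ are distinct. In both cases, the inserted words come from a finite list that depends only on $d$.

Now fix $N$ pairwise non-proportional vectors in $\Q^d$, and let $\phi_1,\ldots,\phi_N$ be their orthogonal projections to $\ker\ee$, suitably rescaled. Generically these are slopes. We claim that, for any constant $C$, the following is also generic. If $i\neq j$, and two zigzags of the kind under consideration are within $C$ of maximal weight for $\phi_i$ and $\phi_j$ respectively, then no letter of one is within distance $C$ of a letter of the other.

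Indeed, in the scaling limit, and conditionally on the endpoints, $(\phi_i,\phi_j)$ traces a non-degenerate planar Brownian bridge along each relator. This uses $d-k\geq2$. The zigzags subconverge to maximal zigzags for the two coordinates. Since a Brownian path is nowhere monotone, the points of a maximal zigzag are distinct, and hence are local extrema. A common local extremum of the two coordinates is a two-sided cone point of angle less than $\pi$, and almost surely there are none \cite{Evans}. This proves the claim.

Let $\mathcal B$ be the set of presentations that have these generic properties but no sharp slope. For $P\in\mathcal B$, let $P_i$ be its modification for $\phi_i$, which has the same matrix $\ee$. The pair $(P_i,i)$ determines $P$ up to boundedly many choices. Suppose that $P_i=P'_j$ with $i\neq j$. By the claim, the words inserted for $i$ are disjoint from those inserted for $j$. Deleting the former leaves $\phi_j$ sharp, which contradicts $P\in\mathcal B$. Hence $N|\mathcal B|$ is at most a constant times the number of presentations with relators of length $n+O(1)$, and the constants do not depend on $N$. So $\mathcal B$ has probability $O(1/N)$, and $N$ was arbitrary. The argument for simple slopes is identical.
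\end{proof}

\subsection{A twisted 2-cycle}

Let $T=\Hom(G,\mathbb G_m)$, which has dimension $d-k$. Call a character $\psi\neq1$ \emph{ordinary} if $H^1(G;\psi)$ has the least possible dimension, $d-k-1$. Given $\chi\in T$, let $Z_\chi$ be the set of $\psi$ such that $\psi$ and $\psi^{-1}\chi$ are ordinary and the cup product
\[
H^1(G;\psi)\times H^1(G;\psi^{-1}\chi)\to H^2(G;\chi)
\]
is degenerate. The \emph{Gauss map} of a hypersurface in $T$ sends a smooth point to its tangent hyperplane, translated to the identity.

\begin{proposition}\label{prop: cycle}
Generically, there is a character $\chi:G\to\overline\Q^\times$ such that:
\begin{enumerate}
\item $H_2(G;\chi^{-1})$ is spanned by a cycle $z$ whose coefficient $z_r$ on every cell is non-zero;
\item the closure of $Z_\chi$ has an irreducible component $Z$ which is a hypersurface with dominant Gauss map.
\end{enumerate}
\end{proposition}
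\begin{proof}
For each prime $p$ we describe an event that implies the conclusion, and that depends only on the images of the relators in a finite quotient of $F$. As in \cite{DT}, it is then enough to show that one of these events occurs almost surely when the $w_r$ are Haar-random elements of $\wh F$. Below, $c$ denotes positive constants independent of $p$.

Condition on $\ee$. Almost surely it has rank $k$ modulo all large $p$. Then $T$ is smooth modulo $p$ and has at least $(p-1)^{d-k}$ rational points. For $1\neq\psi\in T(\F_p)$, let $A_\psi$ be the local ring of $T_{\F_p}$ at $\psi$, modulo the cube of its maximal ideal. Let $L_\psi\cong A_\psi^{d-1}$ consist of the vectors $v\in A_\psi^d$ with $\sum v_i(x_i-1)=0$. The Fox gradient maps $[F,F]$ onto $L_\psi$. This is a map of $\Z[\Z^d]$-modules, and different pairs $(p,\psi)$ correspond to different maximal ideals. By the Chinese remainder theorem, the gradients $\nabla w_r\in L_\psi$ are uniformly distributed and independent as $r,p,\psi$ vary.

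The $k\times(d-1)$ matrices of rank $k-1$ form a smooth variety of codimension $d-k$. So, with probability at least $cp^{k-d}$, the matrix $(\nabla w_r)$ meets this variety transversely at $\psi$, and the relation between its rows involves every row. Almost surely, therefore, there is such a point $\bar\chi$ for infinitely many $p$. By Hensel's lemma it lifts to an isolated, and hence algebraic, point $\chi\in T(\Z_p)$ that satisfies item 1.

A given $\psi\neq1$ fails to be ordinary with probability $O(p^{-2})$. So almost surely, for all large $p$, nine tenths of the points of $T(\F_p)$ are ordinary. Condition on the images of the relators modulo the second derived subgroup, and fix such a $p$ and $\bar\chi$. There are at least $cp^2$ unordered pairs $\{\psi,\psi^{-1}\bar\chi\}$ of distinct ordinary points. For each pair, the cup product evaluated on $z$ is a square matrix over $A_\psi$, of size $d-k-1$.

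If we multiply $w_1$ by $[g,g']$, where $g,g'\in[F,F]$, then this pairing changes by
\[
\pm z_1\bigl(\alpha(g)\beta(g')-\alpha(g')\beta(g)\bigr)~.
\]
We may prescribe the gradient of $g$ at $\psi$ and that of $g'$ at $\psi^{-1}\bar\chi$, and make both vanish at all other points. So these matrices are uniformly distributed and independent. With probability at least $1/4$ the upper left minor of size $d-k-2$ is a unit, and given this the determinant $f$ is uniformly distributed in $A_\psi$. Thus, with probability at least $c/p$, the function $f$ vanishes at $\psi$, its differential does not, and its Hessian in logarithmic coordinates is non-degenerate on the kernel of the differential. This happens for some pair with probability at least $1-e^{-cp}$. By Hensel's lemma again, $\psi$ then lifts to a point where $Z_\chi$ is a smooth hypersurface with \'etale Gauss map.
\end{proof}

\medskip\noindent\textbf{Standing hypotheses.} Until the end of Section \ref{sec: pants}, $G$ satisfies the conclusions of Propositions \ref{prop: slopes} and \ref{prop: cycle}. It also satisfies those of Lemma \ref{lem: standard} for the pairs $(a_i,a_j)$ and $(g,t)$ with $g\in\cS$, under every relabelling of the generators. The group $\Lambda$ is finitely generated and residually finite, and $\wh\Lambda=\wh G=\Pi$. The letter $\Gamma$ stands for either $G$ or $\Lambda$. We often use that, for a finite or profinite $\Pi$-module $M$, the map $H^i(\Pi;M)\to H^i(\Gamma;M)$ is bijective for $i\leq1$ and injective for $i=2$.

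\section{Representation varieties}\label{sec: rep}

In this section we embed $\Lambda$ in a free pro-$\ell$ group. The idea of deducing this from the irreducibility of representation varieties comes from Jaikin-Zapirain's work on the genus of free and surface groups \cite{JZgenus}. Let $\phi$ be a simple slope, rescaled to map onto $\Z$, and let $G_m=\phi^{-1}(m\Z)$.

\begin{proposition}\label{prop: irreducible}
For each $N\geq2$, the variety $\Hom(G_m,\SL_N(\C))$ is irreducible for all large $m$.
\end{proposition}
\begin{proof}
The edges of the infinite cyclic cover of the presentation complex have heights. Fix an integer $c$ greater than the difference between any two heights in one cell. Let $P_m$ be the variety of labellings by $\SL_N(\C)$ of the edges with height in $[0,m+c)$, with trivial product around every cell that they bound. Put $X=P_0$, and let $s_0,s_1:P_m\to X$ be the restrictions to the bottom and top ends. We think of $P_m$ as a space of paths of length $m$ in $X$, since $P_{m+m'}=P_m\times_XP_{m'}$.

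Every $x_r$-edge with $r\leq k$ is the highest edge of exactly one cell, and the lowest edge of exactly one cell. Solving for these edges in turn, we see that $X$ is a power of $\SL_N(\C)$, and that each $s_i$ is a trivial bundle whose fibre is such a power.

\emph{Step 1. For large $m$, the map $(s_0,s_1)$ is a submersion at the general point of every component of every fibre.} A fibre has the form $\Psi^{-1}(1)$, where $\Psi$ sends a labelling of the edges outside the ends to the products around the cells outside the ends. A covector $\eta=(\eta_\sigma)$ that kills the image of $d\Psi$ is a 2-cycle relative to the ends, with coefficients in $\mathfrak{sl}_N^*$. If $\eta$ vanishes on all cells that meet a band of width $c$ between the ends, then inspection of highest and lowest edges shows that $\eta=0$. So the corank of $d\Psi$ is bounded independently of $m$, and a non-zero $\eta$ is non-zero on a number of cells that tends to infinity with $m$.

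Suppose that $d\Psi$ is nowhere onto along some component. At a general point choose $\eta\neq0$. The tangent space of the reduced component has bounded codimension in $\ker d\Psi$, and lies in the radical of the Hessian of $\eta\circ\Psi$ on $\ker d\Psi$. This Hessian is $\omega(\alpha,\beta)=\langle[\alpha\cup\beta],\eta\rangle$. Since $\ker d\Psi$ has bounded codimension in the space of all cocycles, $\omega$ has bounded rank on that space. We show that this is impossible.

Consider the lifts $\sigma$ of the $r$th cell, ordered by height. Let $\alpha^\sigma$ be a cocycle that takes a prescribed value on the second peak of $\sigma$, and is otherwise supported on higher edges labelled $x_1,\ldots,x_k$. Define $\beta^\sigma$ similarly, using the second trough and lower edges. By (\ref{eqn: cup}), a cell contributes to $\omega(\alpha^\sigma,\beta^{\sigma'})$ only through letters $i,j$ in the two supports that form a zigzag together with its highest and lowest letters. If $\sigma\geq\sigma'$ then $h_i-h_j\geq b_r$.

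Discard the cells of those relators $w_{r'}$ with $b_{r'}>b_r$. Because $\phi$ is simple, what remains of $\omega(\alpha^\sigma,\beta^{\sigma'})$ is zero if $\sigma>\sigma'$. If $\sigma=\sigma'$, it is $\pm\eta_\sigma$ applied to the bracket of the two prescribed values, which can be made non-zero whenever $\eta_\sigma\neq0$. So if $\eta$ is non-zero on $n_r$ lifts of the $r$th cell, then
\[
\operatorname{rank}\omega\geq n_r-O\Bigl(1+\sum_{b_{r'}>b_r}n_{r'}\Bigr)~.
\]
Taking the $b_r$ in decreasing order, we find that every $n_r$ is bounded. This contradiction completes Step 1.

It follows that all non-empty fibres have the expected dimension. Also, for every $x\in X$, the map $s_1$ is dominant on $P_m(x)=s_0^{-1}(x)$, and symmetrically. Two dense constructible sets meet, so any two points of $X$ are joined by paths of every large length.

\emph{Step 2. For large $m$, the general fibre of $(s_0,s_1)$ is irreducible.} Let $Y(x,m)\to X$ be the normalization of $X$ in the function field of $P_m(x)$. A path of length $j$ from $x'$ to $x$ embeds $P_m(x)$ in $P_{m+j}(x')$, so $Y(x,m)$ dominates $Y(x',m+j)$. Let $Y$ be one of these covers of least degree. Then $Y(x,m)\cong Y$ for all $x$ and all large $m$.

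The function field of $s_0^*Y=Y\times_XP_1$ is algebraically closed in that of $P_{m+1}(x)=P_m(x)\times_XP_1$. So $s_0^*Y$ dominates $s_1^*Y$ over $P_1$. These covers are irreducible, normal and of the same degree, and hence isomorphic. The branch locus $B$ of $Y$ therefore satisfies $s_0^{-1}B=s_1^{-1}B$. Since any two points are joined by a path, $B$ is empty. But $X$ is simply connected, so $Y=X$, which completes Step 2.

Finally, the variety of closed paths of length $m+m'$ is $P_m\times_{X\times X}P_{m'}$. For large $m$ and $m'$, a dimension count using Step 1 shows that each of its components dominates $X\times X$. By Step 2 it is irreducible. It is also the product of $\Hom(G_{m+m'},\SL_N(\C))$ with a power of $\SL_N(\C)$.
\end{proof}

\begin{corollary}\label{cor: pro-l}
If $\ee$ has rank $k$ modulo a prime $\ell$, then $\Gamma$ embeds in its pro-$\ell$ completion, which is free pro-$\ell$ of rank $d-k$.
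\end{corollary}
\begin{proof}
The relators are part of a basis of the pro-$\ell$ completion of $F$, which proves the last assertion. Let $\gamma\in\Gamma$ die in the pro-$\ell$ completion. We show that it dies in any given finite quotient, which we regard as a group of permutation matrices in $\SL_N(\Z)$.

Let $m$ be a large power of $\ell$, and let $\Gamma_m\leq\Gamma$ correspond to $G_m$. The Schreier formula for the pro-$\ell$ completion, together with the Euler characteristic, gives $b_2(G_m)=0$. So for large $p$ the pro-$p$ completion of $\Gamma_m$ is free, and hence residually torsion-free nilpotent. Finitely generated torsion-free nilpotent groups are residually $\ell$, so $\gamma$ dies in this pro-$p$ completion too.

For large $p$, the $\F_p$-scheme $\Hom(G_m,\SL_N)$ is geometrically irreducible. The scheme $\Hom(\Gamma_m,\SL_N)$ has the same points over every finite $\F_p$-algebra, and so the same completed local rings. It is therefore equidimensional, and the Lang--Weil estimate shows that it is geometrically irreducible. Deformations of the trivial representation have pro-$p$ image. So $\gamma$ acts trivially on a formal neighbourhood of the trivial representation, and hence at every closed point.
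\end{proof}

In particular, $\Gamma$ is residually torsion-free nilpotent, and so admits a bi-invariant order. For a subfield $K$ of $\C$, let $\D_\Gamma$ be the skew field generated by $K\Gamma$ in the Malcev--Neumann ring of series with well-ordered support. We need four facts.

\begin{itemize}
\item[(D1)] The least element of the support defines a homomorphism $\mathrm{lead}:\D_\Gamma^\times\to\Gamma$. If $\Gamma_0$ has finite index, then $\D_\Gamma$ is the direct sum of the $\D_{\Gamma_0}\gamma$ over coset representatives $\gamma$.
\item[(D2)] The rank over $\D_\Gamma$ of a matrix over $K\Gamma$ is the limit of its normalized ranks in the finite quotients along any residual chain of normal subgroups \cite{JZbase,JLA}.
\item[(D3)] The rank over $\D_\Gamma$ of a matrix over $\Z\Gamma$ is at least the rank of its augmentation. This follows from (D2), applied to $\ell$-group quotients for large $\ell$.
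\item[(D4)] Let $K$ be a number field and $\ell$ a prime as above. Every finite subset of $\D_\Lambda$ lies in a subring $\cN\supseteq K\Lambda$ with the following property. There are a proper normal subgroup $U$ of $\ell$-power index and a homomorphism $\theta:U\to\R$ such that the induced representation $K\Lambda\to M_{[\Lambda:U]}(KU)$ extends to a homomorphism from $\cN$ to matrices over the Novikov ring of $(U,\theta)$.
\end{itemize}
The Novikov ring consists of the series that have finitely many terms in each set $\{\theta\leq C\}$. Fact (D4) is Kielak's theorem \cite[Theorem 4.13]{Kielak}, with scalars extended from $\Q$ to $K$; see also \cite{OS}. It applies because the Frattini series of the free pro-$\ell$ completion cuts out a RFRS chain in $\Lambda$.

\section{The abelianization}\label{sec: ab}

The next result is the analogue of what is called regularity in the 3-manifold setting.

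\begin{proposition}\label{prop: regular}
The groups $G$ and $\Lambda$ have the same image in $\Pi^{\mathrm{ab}}$.
\end{proposition}
\begin{proof}
Since its Gauss map is dominant, $Z$ has finite stabilizer in $T$ and lies in no coset of a proper subtorus. Fix a large prime $p$ and an embedding $\overline\Q\subseteq\overline\Q_p$. We may assume that $\chi$ takes unit values, and that the reduction of $Z$ is an irreducible hypersurface with the same properties.

Let $T'=\Hom(\Lambda,\mathbb G_m)$. Unit-valued characters extend to $\Pi$, which gives a locally analytic isomorphism $\Phi:T(\overline\Z_p)\to T'(\overline\Z_p)$. It preserves first cohomology and the vanishing of cup products. So it carries the unit points of $Z_\chi$ to those of the constructible set $Z'\subseteq T'$ that is defined in the same way from $\Lambda$ and $\Phi(\chi)$.

Near a general unit point of $Z$, the map $\Phi$ takes $Z$ to a hypersurface component of the closure of $Z'$. It is linear in logarithmic coordinates, so it intertwines the two Gauss maps. These are generically finite, so this germ of $\Phi|_Z$ is a branch of an algebraic correspondence $\widetilde Z$.

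Let $f_1,\ldots,f_{d-k}$ be a basis of $H_1(G)$ modulo torsion, and let $f\in H_1(\Lambda)$. Regard them as functions on $\widetilde Z$. Then
\[
d\log f=\sum c_i\,d\log f_i~,
\]
where the $c_i\in\Z_p$ are the coordinates of $f$ in $H_1(\Pi;\Z_p)$. Taking residues on a smooth projective model gives $\operatorname{div}f=\sum c_i\operatorname{div}f_i$. No non-trivial monomial in the $f_i$ is constant on $Z$, so the divisors $\operatorname{div}f_i$ are linearly independent. Hence the $c_i$ are rational.

There are therefore an integer $N$ and an algebraic homomorphism $\mu:T\to T'$ with finite kernel such that $\zeta(\psi)=\Phi(\psi)^N\mu(\psi)^{-1}$ depends only on the reduction of $\psi$ in $T(\overline\F_p)$. For a general unit point $\psi$ of $Z$, the translate $\zeta(\psi)\mu(Z)$ is the image under the $N$th power map of a component of the closure of $Z'$. Since $\mu(Z)$ has finite stabilizer, $\zeta$ takes finitely many values on a dense open subset of $Z(\overline\F_p)$. Every element of the identity component $T^0(\overline\F_p)$ is a product of boundedly many elements of this subset and their inverses. So $\zeta$ has finite image on the divisible group $T^0(\overline\F_p)$, and is trivial there.

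Thus the isomorphism $H_1(\Lambda)\otimes\Z_q\to H_1(G)\otimes\Z_q$ is given modulo torsion by the same rational matrix for every prime $q$. This matrix and its inverse are therefore integral. The torsion subgroups correspond automatically.
\end{proof}

So $\chi$, and every homomorphism $G\to\Z$, is also defined on $\Lambda$. Let $K$ be a number field over which $\chi$ and $z$ are defined; we enlarge it when necessary.

\begin{corollary}\label{cor: cycle}
There is a cycle $z'\in H_2(\Lambda;\chi^{-1})$ over $K$ such that, modulo all but finitely many primes of $K$, the cycles $z$ and $z'$ define proportional non-zero functionals on $H^2(\Pi;\chi)$.
\end{corollary}
\begin{proof}
Some cup product $H^1(G;\psi)\times H^1(G;\psi^{-1}\chi)\to H^2(G;\chi)$, with $\psi$ algebraic, is non-zero. Completing at a large prime shows that the same is true for $\Lambda$. Choose $z'$ to detect such a product. Modulo almost every prime, both functionals are non-zero, and $H^2(\Pi;\chi)$ embeds in the one-dimensional space $H^2(G;\chi)$.
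\end{proof}

\section{Discriminants}\label{sec: disc}

From now on $\phi$ is a sharp slope. We multiply $\phi$ and $D$ by the same integer so that $\phi$ takes values in $\Z$. Let $\cO\subseteq K$ be the ring generated by the values of $\chi$ and the $z_r^{\pm1}$.

Let $E$ be a field which is an $\cO$-algebra and over which $z'$ is defined. Call a finite-dimensional representation $V$ of $\Gamma$ over $E$ \emph{admissible} if it has no one-dimensional subrepresentation or quotient over $\overline E$. Let $M=V[\tau^{\pm1}]$, where $g$ acts as $V(g)\tau^{\phi(g)}$, and let $M'=M^*\otimes\chi$. If $V$ is admissible then $H^1(\Gamma;M)$ and $H^1(\Gamma;M')$ are free $E[\tau^{\pm1}]$-modules. They are paired by evaluating the cup product on $z$ or $z'$.

\begin{definition}
Write $|\cdot|$ for the order of an $E[\tau^{\pm1}]$-module, which is defined up to units. The \emph{discriminant} of an admissible representation $V$ is
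\[
\delta_\Gamma(V)=\bigl|\coker\bigl(H^1(\Gamma;M)\to H^1(\Gamma;M')^*\bigr)\bigr|\cdot\bigl|\tors H_1(\Gamma;M^*)\bigr|\cdot\bigl|\tors H_1(\Gamma;M'^*)\bigr|~.
\]
\end{definition}

\begin{lemma}\label{lem: invariance}
If $E$ is finite, of large characteristic, then $\delta_G(V)=\delta_\Lambda(V)$.
\end{lemma}
\begin{proof}
Orders can be computed after completing at each maximal ideal of $E[\tau^{\pm1}]$. By Proposition \ref{prop: regular}, the completions of $M$ and $M'$ are the same profinite $\Pi$-modules for $G$ as for $\Lambda$. So their first homology and cohomology agree. The pairings agree up to a scalar by Corollary \ref{cor: cycle}.
\end{proof}

For a non-zero Laurent polynomial $\delta$, write $p_\nu(\delta)$ for the sum of the $\nu$th powers of its non-zero roots.

\begin{proposition}\label{prop: expansion}
There are elements $X_\nu\in\cO[G]$, for $\nu\geq1$, with the following properties.
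\begin{enumerate}
\item For all admissible $V$, we have $\delta_G(V)\neq0$ and $p_\nu(\delta_G(V))=\tr V(X_\nu)$.
\item Let $\ell$ be a sufficiently large prime, let $g\in\cS$ and $j\geq0$, and put $\nu=-\phi(g)\ell^j$. Then the coefficients of $X_\nu$ on the elements that are conjugate in $\Pi$ to $g^{\ell^j}$ have non-zero sum.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1. A determinant.} Border the matrix $\Omega$ of each relator with an extra row and column of ones, meeting in a zero. Multiply it by $z_r$, and from now on write $\Omega$ for the block sum of the results. Treat the border entries of $(\alpha_i)$ and $(\beta_j)$ as free variables. Then $\sum\Omega_{ij}\langle\alpha_i,\beta_j\rangle$ is a pairing between $M^{d-1}\oplus M^k$ and $M'^{d-1}\oplus M'^k$. Let $\Delta$ be its determinant. We shall see in Step 2 that $\Delta\neq0$.

The border blocks of this pairing are the coboundary maps of $G$ relative to $\langle t\rangle$. So $\Delta$ is the product of the orders of $H^2(G,\langle t\rangle;M)$ and $H^2(G,\langle t\rangle;M')$ with the determinant of the pairing on relative first cohomology. Now use the exact sequence
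\[
0\to H^1(G,\langle t\rangle;M)\to H^1(G;M)\to M/(t-1)\to H^2(G,\langle t\rangle;M)\to H^2(G;M)\to0~,
\]
its analogue for $M'$, and the universal coefficient theorem. We obtain, up to units,
\begin{equation}\label{eqn: Delta}
\Delta=\delta_G(V)\cdot\det(t-1\mid M)\cdot\det(t-1\mid M')~.
\end{equation}

\emph{Step 2. Its leading terms.} For sets of letters $I',J'$ of the same size, let $[I',J']$ be the minor of $\Omega$ on those rows and columns, together with all the border rows and columns. It vanishes unless $I'$ and $J'$ are the peaks and troughs of a zigzag. Let $I$ and $J$ be the peaks and troughs of $\mathcal Z$. The corresponding submatrix $\Omega_0$ is invertible over $\cO$, and Gaussian elimination gives
\[
\Omega=P\,\Omega_0\,Q+S~.
\]
Up to units, $P_{i'i}=[I-i+i',J]$ and $Q_{jj'}=[I,J-j+j']$ for letters $i\in I$ and $j\in J$. Likewise $S_{i'j'}=[I+i',J+j']$ for letters $i'\notin I$ and $j'\notin J$, and the other entries of $S$ vanish.

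We grade by the degree in $\tau$, so that $g$ has degree $\phi(g)$. The degree of $g_i$ differs from $h_i$ by less than $\phi(t)/2$, and the margin of $2$ in the definition of sharpness absorbs these errors.

If $i'$ lies in $y$ then its row of $P$ is the same as that of the peak $x_1$. If $i'$ lies outside $y$ and outside $I$, and $P_{i'i}\neq0$, then sharpness gives $\deg g_{i'}\leq\deg g_i-D$. Consider the square matrix $A$ that sends $(\alpha(x_1),\ldots,\alpha(x_{d-1}))$ to $(\sum_{i'}P_{i'i}\alpha_{i'})_{i\in I}$. After its rows are divided by the $g_i$, it agrees modulo terms of degree at most $-D$ with the identity matrix, except that its first row is $(\partial y/\partial x_1,\ldots,\partial y/\partial x_{d-1})$. The corresponding matrix $B$ for the troughs, normalized in the same way, agrees with the identity.

Next we bound the effect of $S$. Suppose that $S_{i'j'}\neq0$ and $(\Omega_0^{-1})_{ji}\neq0$, for letters $i\in I$ and $j\in J$. The second condition says that $[I-i,J-j]\neq0$. By the Desnanot--Jacobi identity, either $[I-i+i',J-j+j']\neq0$, or both $[I-i+i',J]$ and $[I,J-j+j']$ are non-zero. In either case sharpness gives
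\[
\deg(g_{j'}^{-1}g_{i'})\leq\deg(g_j^{-1}g_i)-D~.
\]
Since $S$ vanishes on the border, it follows that $\Delta$ is a constant multiple of $\det A\cdot\det B\cdot\det(1+C)$, where $C$ is a matrix of series over $\cO[G]$ whose terms have degree at most $-D$.

Altogether, $\Delta$ is a unit multiple of $\det(1-\mathbf E)$, where $\mathbf E$ is a matrix of series over $\cO[G]$, independent of $V$, whose terms have negative degree. Modulo terms of degree at most $-D$, the matrix $\mathbf E$ has only one non-zero row, and the diagonal entry of that row is $u_1+\cdots+u_d$.

\emph{Step 3. Closed paths.} Regard the terms of $\mathbf E$ as the labelled edges of a directed graph, each with length equal to minus its degree. Logarithmic differentiation shows that $p_\nu(\Delta)$ is the trace on $V$ of
\[
Y_\nu=\sum_\gamma|\gamma|\cdot\mathrm{label}(\gamma)^{\nu/|\gamma|}~,
\]
where $\gamma$ ranges over the primitive cyclic paths whose length $|\gamma|$ divides $\nu$. By (\ref{eqn: Delta}), item 1 holds for an element $X_\nu$ that differs from $Y_\nu$ by a multiple of a power of $t$. No power of $t$ is conjugate to $g^{\ell^j}$, by item 2 of Lemma \ref{lem: standard}. So it is enough to prove item 2 for $Y_\nu$.

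We reduce modulo a prime of $\cO$ above $\ell$, as in the proof of Zalesskii's theorem on traces of idempotents \cite{Zal}. Only the paths whose length divides $\phi(g)$ survive. These are shorter than $D$, so their labels are positive words in the $u_i$, with coefficient $1$. One of them contributes a conjugate of $g^{\ell^j}$. The sum in question is therefore congruent to a positive integer that is bounded independently of $\ell$ and $j$. For large $\ell$, it is not zero.
\end{proof}

\section{Conjugacy classes in the profinite completion}\label{sec: conj}

We now expand the discriminant in terms of $\Lambda$, and compare.

\begin{proposition}\label{prop: conj}
Every element of $\cS$ has a positive power that is conjugate in $\Pi$ to an element of $\Lambda$.
\end{proposition}
\begin{proof}
Let $\D=\D_\Lambda$, with coefficients in the number field $K$. We first rewrite the discriminant in terms of $M$ alone. It is the order of
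\[
\mathcal T(M)=\coker\bigl(z'\cap{}:H^1(\Lambda;M)\to H_1(\Lambda;M\otimes\chi^{-1})\bigr)\oplus\tors\coker d^1~,
\]
where $d^1$ is the Fox matrix, with coefficients in $M$, of any sufficiently large finite set of relators of $\Lambda$. This formula also makes sense for $M=\D[\tau^{\pm1}]$, where $\tau$ is central and $\lambda$ acts as $\lambda\tau^{\phi(\lambda)}$.

The ring $\D[\tau^{\pm1}]$ is a principal ideal domain. Choose finitely many relators that carry $z'$, and that make all the others redundant in both the chain and the cochain complex over this ring. Diagonalize the finitely many matrices that enter the computation of $\mathcal T$. This involves finitely many elements of $\D$, among which we include the inverses of the extreme coefficients of the diagonal entries. Apply (D4) to these elements, with a large prime $\ell$, to obtain $\cN$, $U$ and $\theta$.

Over $\cN[\tau^{\pm1}]$, all the kernels and cokernels in the computation are free $\cN$-modules. So they commute with base change from $\cN$. They also embed in their extensions to $\D$, so the omitted relators are already redundant over $\cN[\tau^{\pm1}]$. Hence there is a square matrix $\mathbf M$ over $\cN$, given by the action of $\tau$ on the torsion of $\mathcal T$, such that
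\[
\delta_\Lambda(V)=\det(\tau-V(\mathbf M))
\]
whenever $V$ is admissible, extends to $\cN$ and has non-zero discriminant.

Let $A$ be the free abelianization of $U$, and write $[\lambda]$ for the image of $\lambda$ in $A$. We use the same notation for the map $\overline U\to\wh A$. Let $W$ be a representation of $U$ over $K$ with finite image, and let $V_W$ be the representation of $\Lambda$ over $K(A)$ induced from $\lambda\mapsto[\lambda]W(\lambda)$. It is admissible because $b_1(U)>b_1(\Lambda)$.

The representation $V_W$ is defined over $\cO'[A]$, for a finitely generated subring $\cO'$ of $K$. By generic freeness, its discriminant specializes correctly at all closed points of a non-empty open subset of $\operatorname{Spec}\cO'[A]$. At these points, Lemma \ref{lem: invariance} and Proposition \ref{prop: expansion} apply. So $\delta_\Lambda(V_W)\neq0$, and if $X_\nu=\sum c_gg$ then $p_\nu(\delta_\Lambda(V_W))$ takes the same values at these points as
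\[
\mu=\sum_{g\in G\cap\overline U}\ \sum_{q\in\Pi/\overline U}c_g\,\tr W(g^q)\,[g^q]\ \in K[\wh A]~.
\]
Here $K[\wh A]$ is the abstract group ring. Write $p_\nu(\delta_\Lambda(V_W))=f/f'$ with $f,f'\in K[A]$. The ring $K[\wh A]$ is a domain, and characters of finite order separate its elements, so $f=f'\mu$. Decomposing along the cosets of $A$, we see that $\mu$ lies in $K[A]$ and equals $f/f'$.

On the other hand, $V_W$ extends to $\cN$ once we complete $K[A]$ with respect to $\theta$. Let $\sum c'_\lambda\lambda$ be the trace of $\mathbf M^\nu$, regarded as a matrix over the Novikov ring of $(U,\theta)$. It does not depend on $W$, and
\begin{equation}\label{eqn: trace}
\sum_{g,q}c_g\,\tr W(g^q)\,[g^q]=\sum_{\lambda\in U}c'_\lambda\,\tr W(\lambda)\,[\lambda]~.
\end{equation}
By linearity, we may replace $\tr W$ by any locally constant class function on $\overline U$.

Now take an element of $\cS$, let $g_0$ be its $\ell^j$th power, where $\ell^j=[\Lambda:U]$, and put $\nu=-\phi(g_0)$. On each side of (\ref{eqn: trace}), only finitely many elements have image $[g_0]$. Choose a class function that equals $1$ at $g_0$ and vanishes on those of them that are not conjugate to $g_0$ in $\overline U$. By item 2 of Proposition \ref{prop: expansion}, the coefficient of $[g_0]$ on the left is not zero. So some $\lambda$ on the right is conjugate to $g_0$.
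\end{proof}

\section{Pairs of pants}\label{sec: pants}

In this section we promote Proposition \ref{prop: conj} to a single conjugation. The coefficient field is now $K=\Q_p$ for some prime $p$, embedded in $\C$.

Let $N_1\geq N_2\geq\cdots$ be a basis of open normal subgroups of $\Pi$. Let $R$ be the quotient of $\prod K[\Pi/N_i]$ by the ideal of sequences whose normalized rank tends to zero along a fixed non-principal ultrafilter. It contains $\Pi$, has an involution $*$ that inverts group elements, and is stably finite. For a clopen set $Y\subseteq\Pi$, let $R_Y$ consist of the elements supported on $Y$. By (D2), both $\D_G$ and $\D=\D_\Lambda$ embed in $R$. If $H$ is an open subgroup then $\D\cap R_H=\D_{\Lambda\cap H}$. The components of an element of $\D$ along the cosets of $H$ again lie in $\D$.

The modules $H_1(N_i;K)$ give rise in the same way to a left $R$-module $\mathcal H$. We have
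\[
\mathcal H=R\otimes_{\D_\Gamma}H_1(\Gamma;\D_\Gamma)
\]
for both groups $\Gamma$. For the finitely presented group $G$ this follows from (D2), and the rank is $d-k-1$ by (D3). For $\Lambda$, the right-hand side surjects onto $\mathcal H$ and has rank at most $d-k-1$ by (D3), so the surjection is an isomorphism.

Call the elements of $\mathcal V=H_1(\Lambda;\D)\subseteq\mathcal H$ \emph{rational}. By Shapiro's lemma, $\mathcal H$ and $\mathcal V$ do not change if $\Pi$ and $R$ are replaced by $H$ and $R_H$. In particular, $\mathcal H=R_H\otimes_{\D_{\Lambda\cap H}}\mathcal V$.

For non-trivial $a,b\in G$, consider the class
\[
\xi(a,b)=(a-1)^{-1}da-(b-1)^{-1}db\ \in H_1(G;\D_G)~,
\]
where $d$ is the universal derivation. It does not change when $a$ and $b$ are replaced by powers. By (D3) and item 2 of Lemma \ref{lem: standard}, $\xi(a_i,a_j)\neq0$ for $i\neq j$. Put
\[
\kappa(a,b)=(1-a)^{-1}+(1-b)^{-1}-1~,
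\]
and note that $\kappa^*=-\kappa$.

\begin{lemma}\label{lem: pants}
Suppose that $\xi=\xi(a,b)\neq0$, and that $a$, $b$ and $ab$ have positive powers conjugate into $\Lambda$. For every open subgroup $H$ containing $a$ and $b$, there is a unit $J\in R_H$ such that $J^{-1}\xi$ is rational and $J^{-1}\kappa(a,b)(J^*)^{-1}\in\D$.
\end{lemma}
\begin{proof}
Since $\Lambda$ is dense, each $g\in\{a,b,ab\}$ has a positive power that is conjugate in $H$ to some $\lambda_g\in\Lambda\cap H$. Consider the continuous second cohomology of $H$ with coefficients in $K$, relative to the three procyclic subgroups generated by $a$, $b$ and $ab$. It classifies central extensions of $H$ by $K$ together with lifts of these elements, or equivalently with lifts of the $\lambda_g$.

A splitting of such an extension over $\Gamma\cap H$ has relatively compact image, and so extends to $H$. This space therefore embeds in the corresponding relative cohomology of $G\cap H$, which shows that it is finite-dimensional. It also embeds in $H^2(\Lambda\cap H,\{\langle\lambda_g\rangle\};K)$. Hence evaluation on the pair of pants with boundary $a,b,ab$ agrees with evaluation on some relative 2-cycle of $\Lambda\cap H$.

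Let $\alpha,\beta$ be cocycles on $H$ with values in $K[H/N_i]$, paired by $(m,n)\mapsto m^*n$. Suppose that $\alpha(g)=(g-1)m_g$ and $\beta(g)=(g-1)n_g$ for $g\in\{a,b,ab\}$. These conditions have normalized codimension tending to zero, so they cost nothing in the limit. Then $\alpha\cup\beta$ is a relative class, and its value on the pair of pants is
\[
\alpha(a)^*a\beta(b)-m_a^*\beta(a)-m_b^*\beta(b)+m_{ab}^*\beta(ab)~.
\]
Now pass to $R_H$. Adding coboundaries, we may assume that $m_a=0=n_b$. The value becomes
\[
\bigl((a^{-1}-1)(ab-1)^{-1}a(b-1)m_b\bigr)^*n_a=(\kappa^{-1}m_b)^*n_a=\alpha(\xi)^*\kappa^{-1}\beta(\xi)~.
\]

Computed instead on the relative cycle of $\Lambda\cap H$, the value is a finite linear combination of terms $\alpha(\lambda)^*\lambda\beta(\lambda')$ and $((\lambda_g-1)^{-1}\alpha(\lambda_g))^*\beta(\lambda_g)$. So it lies in $\D$ whenever $\alpha$ and $\beta$ map $\Lambda\cap H$ into $\D$.

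Let $\xi_i\in R_H$ be the coordinates of $\xi$ in a basis of $\mathcal V$ over $\D_{\Lambda\cap H}$. We have shown that the matrix $(\xi_i^*\kappa^{-1}\xi_j)$ has entries in $\D_{\Lambda\cap H}$. The vector $\xi$ is unimodular, being a non-zero element of $H_1(G;\D_G)$. So the rows of this matrix span $R_H\xi$, and hence $\xi=Jv$ for a rational vector $v$ and a unit $J\in R_H$. Substituting back gives $J^*\kappa^{-1}J\in\D$.
\end{proof}

The condition that $J^{-1}\xi$ is rational determines the coset $J\D^\times$. In particular, this coset does not depend on $H$.

\begin{lemma}\label{lem: frame}
Let $(a,b)=(a_i,a_j)$ with $i\neq j$, and let $J^{-1}\xi(a,b)$ be rational. Then $J^{-1}aJ$ and $J^{-1}bJ$ lie in $\D$, and $J\D^\times$ meets $R_U$ for every open subgroup $U$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop: conj}, Lemma \ref{lem: pants} applies to $(a^m,b^{m'})$ for $1\leq m,m'\leq4$, always with the same $\xi$. Now
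\[
\kappa(a,b)-\kappa(a^2,b)=\frac{a}{1-a^2}~,\qquad\kappa(a^2,b)-\kappa(a^4,b)=\frac{a^2}{1-a^4}~.
\]
Dividing one by the other, we obtain $J^{-1}(a+a^{-1})J\in\D$. The same holds for $b$.

Let $\mathcal U$ be the set of open subgroups $H$ such that $J\D^\times$ meets $R_H$. It contains every open subgroup that contains $a^4$ and $b^4$. It is also closed under intersection. Indeed, let $H,H'\in\mathcal U$ and put $U=H\cap H'$. Both $R_H\xi$ and $R_{H'}\xi$ are spanned over $R_U$ by rational vectors, and hence so is their intersection $R_U\xi$. If $r\in R_U$ and $r\xi$ is a non-zero rational vector, then $r^{-1}\in J\D^\times$.

The closure of $\langle a,b\rangle$ is free profinite on $a$ and $b$. So there is $H\in\mathcal U$ with $HaH\neq Ha^{-1}H$. Take $J\in R_H$. Then $J^{-1}aJ$ is the component of $J^{-1}(a+a^{-1})J$ supported on $HaH$, and therefore lies in $\D$. The same argument applies to $b$.

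Next, let $H\in\mathcal U$ be arbitrary, take $J\in R_H$, and let $g\in\{a^{\pm1},b^{\pm1}\}$. Write $g=h\lambda$ with $h\in gHg^{-1}$ and $\lambda\in\Lambda$. Then
\[
(gJg^{-1})h=J(J^{-1}gJ)\lambda^{-1}\in J\D^\times~,
\]
so $gHg^{-1}\in\mathcal U$. Thus $\bigcap\mathcal U$ is a normal subgroup of $\overline{\langle a,b\rangle}$ contained in $\overline{\langle a^4,b^4\rangle}$. The latter is a proper free factor of an open subgroup of $\overline{\langle a,b\rangle}$, and is malnormal in that open subgroup. So $\bigcap\mathcal U=1$. By compactness, every open subgroup contains a member of $\mathcal U$.
\end{proof}

\begin{proposition}\label{prop: inclusion}
There is an element $x\in\Pi$ such that $x^{-1}Gx\leq\Lambda$.
\end{proposition}
\begin{proof}
Write $\xi_{ij}=\xi(a_i,a_j)=J_{ij}v_{ij}$, with $v_{ij}$ rational. We claim that $J_{1j}\in J_{12}\D^\times$ for every $j>2$. If $\xi_{12}$ and $\xi_{1j}$ are linearly dependent over $\D_{G\cap U}$ for every open $U$, then their ratio lies in $\bigcap\D_{G\cap U}=K$, and the claim is clear. Otherwise they are independent over $R_U$ for some $U$. By Lemma \ref{lem: frame}, we may take $J_{12},J_{1j},J_{2j}$ in $R_U$. Since $\xi_{2j}=\xi_{1j}-\xi_{12}$, we have
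\[
v_{2j}=J_{2j}^{-1}J_{1j}v_{1j}-J_{2j}^{-1}J_{12}v_{12}~.
\]
The vectors $v_{1j}$ and $v_{12}$ are rational and independent over $R_U$, so both coefficients lie in $\D$. This proves the claim.

The $a_i$ generate $G$, so $J=J_{12}$ satisfies $J^{-1}gJ\in\D^\times$ for all $g\in G$. For each open normal subgroup $U$, write $J=r_Uc_U$ with $r_U\in R_U$ and $c_U\in\D^\times$. If $U'\leq U$ then $c_{U'}c_U^{-1}\in\D\cap R_U$. So the elements $\mathrm{lead}(c_U)$ of $\Lambda$ converge to some $x\in\Pi$, and are congruent to $x$ modulo $U$. For $g\in G$ we have
\[
J^{-1}gJ=c_U^{-1}(r_U^{-1}gr_U)c_U~,
\]
and the middle factor lies in $\D\cap R_{gU}$. By (D1), $\mathrm{lead}(J^{-1}gJ)$ is congruent to $x^{-1}gx$ modulo $U$. This holds for every $U$, so $x^{-1}gx=\mathrm{lead}(J^{-1}gJ)\in\Lambda$.
\end{proof}

\section{Virtually special groups}\label{sec: special}

We now drop the standing hypotheses and prove Theorem \ref{thm: C}. Let $G\leq\Lambda$ be finitely generated, residually finite groups such that $\wh G\to\wh\Lambda$ is an isomorphism. As in \cite{JL}, the main tool is Grothendieck's theorem \cite{Groth}: for every commutative ring $S$, every homomorphism $G\to\mathrm{GL}_N(S)$ extends uniquely to $\Lambda$. We apply it over the polynomial ring $\R[u]$, using the following variant of Nagao's theorem \cite{Nagao}.

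Let $E$ be a Euclidean space, and give $E\oplus\R o$ the Lorentzian form with $o\perp E$ and $(o,o)=-1$. For a unit vector $x\in E$, put $\bar x=x+o$. For a polynomial $p(u)$ with values in $x^\perp\subseteq E$, consider the Eichler transformation
\[
\epsilon_x(p):v\mapsto v+(v,\bar x)p-(v,p)\bar x-\tfrac12(p,p)(v,\bar x)\bar x~.
\]
These transformations are orthogonal, and $\epsilon_x(p)\epsilon_x(p')=\epsilon_x(p+p')$. Let $U_x$ be the group of those with $p(0)=0$.

\begin{lemma}\label{lem: Nagao}
The group $\mathcal K$ of orthogonal transformations over $\R[u]$ that equal the identity at $u=0$ is the free product of the subgroups $U_x$.
\end{lemma}
\begin{proof}
Consider the polynomial vectors $v$ with $(v,v)=-1$ and $v(0)=o$. If $v\neq o$ then its leading coefficient is isotropic, so is a multiple of $\bar x$ for a unique $x$. We call $x$ the direction of $v$.

Fix $x$, and write $v=a\bar x+q+b(x-o)/2$, with $q$ taking values in $x^\perp$. Then $b=(v,\bar x)$ and $2ab+(q,q)=-1$. The vector $v$ has direction $x$ exactly when $\deg b<\deg v$. The transformation $\epsilon_x(p)$ fixes $b$ and replaces $q$ by $q+bp$.

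If $v$ does not have direction $x$, then a non-trivial element of $U_x$ takes it to a vector of degree $\deg b+2\deg p$ and direction $x$. So the $U_x$ generate their free product, by ping-pong. If $v$ has direction $x$, then division with remainder gives a polynomial $p$ with $p(0)=0$ and $\deg(q+bp)\leq\deg b$. Then $\epsilon_x(p)v$ has smaller degree than $v$. So the free product acts transitively on these vectors. Finally, the stabilizer of $o$ in $\mathcal K$ is trivial, since a polynomial map to the compact group $\mathrm O(E)$ is constant.
\end{proof}

\begin{proposition}\label{prop: RAAG}
Every homomorphism from $G$ to a right-angled Artin group $A$ extends to $\Lambda$.
\end{proposition}
\begin{proof}
We use induction on the number of standard generators. Let $s$ be one of them, let $B$ be generated by the others, and let $C$ be generated by those others that commute with $s$. Then $A=\bigl(\ast_{B/C}\,\Z\bigr)\rtimes B$. By induction, the composite $G\to A\to B$ extends to a homomorphism $\pi:\Lambda\to B$.

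We need an orthogonal representation $E_0$ of $B$ with a unit vector $e$ whose stabilizer is exactly $C$. The following construction goes back to Agol. Embed $B$ in a right-angled Coxeter group by sending each generator to a product of two involutions \cite{HsuWise}. Then $C$ is the intersection of $B$ with a standard parabolic subgroup. Adjoin one more involution, commuting with exactly the generators of that subgroup. Take the reflection representation in which non-commuting generators have inner product $-h$, and let $e$ be the new simple root. This representation is faithful for $h=1$, and hence for transcendental $h$. It is positive definite for small $h$. An element of $B$ that fixes $e$ commutes with the new involution, and so lies in $C$.

Let $E=E_0\oplus\R f$, where $B$ fixes $f$. Sending $s$ to $\epsilon_e(uf)$ extends this representation to a representation of $A$ on $E\oplus\R o$ over $\R[u]$. Its pullback to $G$ extends to $\Lambda$. By uniqueness, the extension is orthogonal, and is given by $\pi$ at $u=0$. We therefore obtain a homomorphism $\Lambda\to\mathcal K\rtimes B$.

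By Lemma \ref{lem: Nagao}, there is a $B$-equivariant homomorphism $\mathcal K\to\ast_{B/C}\,\Q$ defined as follows. It kills $U_x$ if $x\notin Be$. If $x\in Be$, it takes the coefficient of $uf$ in $p$ and applies a fixed $\Q$-linear retraction $\R\to\Q$. Composing, we obtain a homomorphism $\Lambda\to(\ast_{B/C}\,\Q)\rtimes B$ that extends $G\to A$.

Since $\Lambda$ is finitely generated, its image lies in $A'=(\ast_{B/C}\,\frac1m\Z)\rtimes B$ for some $m$. The group $A'$ is a copy of $A$, in which the original group is generated by $B$ and $s^m$. This subgroup is a retract of a subgroup of index $m$, and so is separable. But $G$ is profinitely dense in $\Lambda$, so the image of $\Lambda$ lies in $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: C}]
A subgroup $G_0$ of finite index in $G$ is a virtual retract of a right-angled Artin group $A$, and so is separable in $A$ \cite{HW}. Let $\Lambda_0$ be the corresponding subgroup of $\Lambda$. By Proposition \ref{prop: RAAG}, the inclusion $G_0\to A$ extends to $\Lambda_0$, and by separability the extension has image $G_0$. This retraction $\Lambda_0\to G_0$ induces an isomorphism of profinite completions. Since $\Lambda_0$ is residually finite, the retraction is injective, and so $\Lambda_0=G_0$. Finally, $[\Lambda:\Lambda_0]=[G:G_0]$, so $\Lambda=G$.
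\end{proof}

\begin{proof}[Proof of Theorems \ref{thm: A} and \ref{thm: B}]
The standing hypotheses on $G$ hold generically, by Section \ref{sec: generic}. Identify $\Lambda$ with $\Phi(\Lambda)$. By Proposition \ref{prop: inclusion}, $\Lambda$ contains a conjugate of $G$. This inclusion induces an isomorphism of profinite completions, since both are identified with $\Pi$. The group $G$ is virtually special, so Theorem \ref{thm: C} shows that the conjugate equals $\Lambda$.
\end{proof}

\end{document}
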